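\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}

\begin{document}

\title{On the Rigidity of Hypersurfaces in $\R^4$: The Beez--Killing Theorem Below the H\"older Exponent $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Beez and Killing, a smooth hypersurface in $\R^4$ with nonvanishing Gauss--Kronecker curvature is determined by its metric, even locally. By the Nash--Kuiper theorem this fails for $C^1$ immersions. We show that it remains true for $C^{1,\alpha}$ immersions whenever $\alpha>\alpha_0$, where $\alpha_0$ is a universal number strictly smaller than Borisov's exponent $\frac23$. In particular, such isometric immersions of positively curved three-manifolds into $\R^4$ are smooth, locally convex and rigid.

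Below $\frac23$ the chain rule for the Hessian determinant contains a cubic defect term, which commutator estimates cannot remove. We prove that this term vanishes by studying its action on the connected components of the level bands of one partial derivative. The number $\alpha_0$ is obtained by compactness and is not explicit.
\end{abstract}

\noindent\textbf{Keywords:} isometric immersions, rigidity, Gauss equation, distributional Jacobian

\noindent\textbf{Mathematics Subject Classification:} 53C24 (primary), 53A07, 35J96, 35D30 (secondary)

\section{Introduction}

This paper concerns isometric immersions $X$ of a smooth three-dimensional Riemannian manifold $(M,g)$ into $\R^4$. These are the solutions of
\begin{equation}\label{iso}
\partial_iX\cdot\partial_jX=g_{ij},\qquad 1\le i,j\le3 .
\end{equation}
If $X$ is smooth, its shape operator $A$ satisfies the Gauss equation
\begin{equation}\label{gauss}
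\cof A=\mathcal G,\qquad \mathcal G:=\tfrac12\,\mathrm{Scal}\cdot\mathrm{Id}-\mathrm{Ric}.
\end{equation}
Up to sign, $\mathcal G$ is the Einstein tensor. Where it is invertible, \eqref{gauss} gives $A=\pm(\det\mathcal G)^{1/2}\mathcal G^{-1}$, so that $g$ determines $X$ up to a Euclidean isometry. This is the theorem of Beez \cite{beez} and Killing \cite{killing}. We ask how much regularity it needs, and prove the following.

\begin{theorem}\label{main}
There is a number $\alpha_0<\frac23$ with the following property. Let $(M,g)$ be a connected smooth Riemannian three-manifold. Suppose that at every point $\mathcal G$ is invertible and at least one sectional curvature is positive. If $\alpha>\alpha_0$, then every isometric immersion $X\in C^{1,\alpha}_{\rm loc}(M;\R^4)$ is smooth, and any two of them differ by an isometry of $\R^4$.
\end{theorem}

The hypothesis holds for the metric of every smooth hypersurface with $\det A\neq0$, because two of the three principal curvatures have the same sign. It also holds for every metric of positive sectional curvature. In that case $A$ is definite, and if $M$ is closed then $X$ is a convex embedding by Hadamard's theorem. For example, a $C^{1,\alpha}$ isometric immersion of a connected open piece of the round three-sphere, however small, is standard.

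Nash \cite{nash} and Kuiper \cite{kuiper} showed that there is no rigidity in the class $C^1$. Their construction has been carried out in $C^{1,\alpha}$ for small $\alpha$, see \cite{cds,dis,chi,inauen} and the references therein. In the opposite direction, Borisov \cite{borisov} proved that positively curved two-spheres are rigid in $C^{1,\alpha}$ for $\alpha>\frac23$. Conti, De Lellis and Sz\'ekelyhidi \cite{cds} gave a short proof by commutator estimates. Flat and nonnegatively curved surfaces were treated in \cite{dp,pakzad}, the Monge--Amp\`ere equation in \cite{lp}, and the class $C^1\cap W^{1+2/3,3}$ in \cite{nn}. All of these results stop at $\frac23$. In even dimension $n$, bounded extrinsic curvature was obtained in \cite{bo} for $\alpha>\frac n{n+1}$, assuming that the Pfaffian is positive. The value $\frac12$ has been proposed as the true threshold, see \cite{gromov,di}.

The exponent $\frac23$ is the one at which the chain rule for the Jacobian of a planar H\"older map becomes critical, see \cite{go}. For general maps it cannot be lowered. Indeed, the discs constructed by Wenger and Young \cite{wy} show that for $\frac12<\alpha<\frac23$ a vanishing Jacobian does not force the degree to vanish. We therefore have to use that our maps are gradients.

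In the manner of Duchon and Robert \cite{dr}, we record the failure of the chain rule in a defect term $q$. We then test the resulting identity with arbitrary functions of a single partial derivative $u$, separately on each connected component of a set $\{p_1<u<p_2\}$. For smooth functions this amounts to the partial Legendre transform. That a scalar structure can exclude a defect beyond the reach of commutator estimates is familiar from Dafermos' theorem on continuous solutions of conservation laws \cite{dafermos}.

The paper is organised as follows. Section \ref{s2} introduces $q$ for functions of two variables and derives the identities which it satisfies. In section \ref{s3} we show that, if $q\ne0$ and $\alpha$ is close to $\frac23$, then $q$ is almost constant on a suitable region. Section \ref{s4} contains estimates for the level bands in that region. In section \ref{s5} these lead to a contradiction. The level curves of $u$ turn out to be almost straight on the graph, whereas a constant nonzero defect forces them to carry excess length. In section \ref{s6} we apply the planar result to plane sections of a hypersurface and prove Theorem \ref{main}. We conclude in section \ref{s7}. Appendix \ref{app} collects standard facts on products of H\"older distributions, and explains the notation $T=O(r^\beta)$.

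\section{The chain rule and its defect term}\label{s2}

In sections \ref{s2}--\ref{s5}, $U$ is an open square with coordinates $x=(t,y)$. We call $t$ the time and $y$ the height. We take $v\in C^{1,\alpha}(U)$ with $\frac{13}{20}\le\alpha<\frac23$ and set
\[
u:=\partial_yv,\qquad \epsilon:=2-3\alpha,\qquad \mathcal J[\phi]:=(\nabla v)^*\big(\phi(p_2)\,dp_1\wedge dp_2\big),\qquad F:=\mathcal J[1].
\]
For smooth $v$ one has $\mathcal J[\phi]=\phi(u)\det\nabla^2v$. We make two assumptions.
\begin{itemize}
\item[(H1)] $F\in C^{-\epsilon}_{\rm loc}(U)$.
\item[(H2)] There is $c_v>0$ such that $\osc u\ge c_v\delta^3$ on every vertical segment of length $\delta$.
\end{itemize}
The \emph{defect term} is $q:=\mathcal J[p]-uF$. Constants with the subscript $v$ may depend on $v$.

\begin{proposition}
We have $q\in C^{-\epsilon}_{\rm loc}(U)$, and for every smooth $\Phi$,
\begin{equation}\label{chain}
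\partial_t^2\Phi(u)=\partial_y\big(\Phi'(u)v_{tt}\big)-\Phi''(u)F-\Phi'''(u)q .
\end{equation}
\end{proposition}

\begin{proof}
Fix $x_0$ and let $p_0=u(x_0)$. By Lemma \ref{prod},
\[
q=\mathcal J[p-p_0]-(u-p_0)F=O(r^{-\epsilon})
\]
at $x_0$. This proves the first claim. By Taylor's formula and the same lemma,
\[
\mathcal J[\phi]=\phi(p_0)F+\phi'(p_0)\big(q+(u-p_0)F\big)+O(r^{4\alpha-2})=\phi(u)F+\phi'(u)q+O(r^{4\alpha-2}).
\]
Since $4\alpha>2$, we get $\mathcal J[\phi]=\phi(u)F+\phi'(u)q$. Finally,
\[
\mathcal J[\Phi'']=-d(\Phi'(u)\,dv_t)=\partial_y(\Phi'(u)v_{tt})-\partial_t^2\Phi(u),
\]
because $\partial_yv_t=\partial_tu$.
\end{proof}

The following result is proved in sections \ref{s3}--\ref{s5}.

\begin{theorem}\label{planar}
There is a universal $\alpha_0<\frac23$ such that (H1) and (H2) imply $q=0$ whenever $\alpha_0<\alpha<\frac23$.
\end{theorem}

\subsection{Cells and truncations}

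Let $\pi:=(t,u)$. A \emph{rectangle} with half-sides $(\ell,a)$ is a set
\[
R=I\times J=[t_c-\ell,t_c+\ell]\times(p_c-a,p_c+a).
\]
We write $kR=kI\times kJ$ for its concentric dilates.

\begin{definition}
A \emph{cell} over $R$ is a connected component $B$ of $\pi^{-1}(R)$. Its \emph{hull} is the set whose slice $H_t$ at each time $t$ is the convex hull of the slice $B_t$.

A \emph{truncation} over $R$ is a continuous function $\bar u:I\times\R\to\bar J$ such that $\{\bar u\in J\}$ is a bounded union of cells over $R$, on which $\bar u=u$. It is \emph{rising} if $\bar u=\inf J$ for $y\ll0$ and $\bar u=\sup J$ for $y\gg0$.
\end{definition}

By (H2), every cell satisfies
\begin{equation}\label{diam}
\operatorname{diam}B\le C_v(a+\ell^\alpha)^{1/3}.
\end{equation}
We only use small cells near a compact subset of $U$, so $\partial U$ plays no role.

Each cell $B$ has its own truncation $u_B$. Indeed, the strip $I\times\R$ is unicoherent, so every component of the complement of $B$ has a connected relative boundary. On that boundary $u$ is identically $\inf J$ or identically $\sup J$, and we give $u_B$ this value on the whole component. We call $B$ rising if $u_B$ is rising. A truncation over $R$ induces one over each smaller rectangle, by restricting its domain and cutting off its values.

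Let $\bar u$ be a truncation and let $\Phi'''$ be smooth with compact support in $J$. Then $\Phi$ is a polynomial $P_\pm$ near and beyond each end of $J$. We define $\zeta=\Phi\langle\bar u\rangle$ to be $\Phi(u)$ where $\bar u\in J$, $P_+(u)$ where $\bar u=\sup J$, and $P_-(u)$ where $\bar u=\inf J$. We write $\zeta''=\Phi''(\bar u)$ and $\zeta'''=\Phi'''(\bar u)$.

Since \eqref{chain} is local, it holds for $\zeta$. It still holds if we multiply $\zeta$ by the indicator function of a set near whose relative boundary $\zeta$ is given by the zero polynomial. If $\zeta$ has bounded support and $\mu(t)=\int\zeta\,dy$, we may integrate in $y$. We test with $\phi_h:=(h-|t-t_0|)_+$, which is a limit in $C^{1/2}$ of smooth functions, and find
\begin{equation}\label{two}
\delta_h^2\mu(t_0):=\mu(t_0-h)-2\mu(t_0)+\mu(t_0+h)=-\langle q,\phi_h\zeta'''\rangle-\langle F,\phi_h\zeta''\rangle .
\end{equation}
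If $\zeta$ is only defined for $t_0\le t\le t_1$ and vanishes near $t=t_1$, we obtain in the same way
\begin{equation}\label{one}
\mu(t_0)=-\langle q,(t-t_0)_+\zeta'''\rangle-\langle F,(t-t_0)_+\zeta''\rangle .
\end{equation}
There is a symmetric formula with the time reversed.

\begin{lemma}\label{top}
(a) If $\bar u$ is a rising truncation, then $\{\bar u\in J\}$ contains a rising cell.

(b) Let $B$ be a cell over $I\times J$, let $B^+\supset B$ be a cell over a larger rectangle, and set $\bar u=u_{B^+}$. For $t_0$ in the interior of $I$, call a bounded component of $\{\bar u>\sup J,\ t_0\le t\le\max I\}$ a \emph{right pocket} if it misses the line $t=\max I$. Define left pockets symmetrically. Then each point of $H_{t_0}$ with $\bar u>\sup J$ lies in a right or a left pocket. The same holds for $\bar u<\inf J$.
\end{lemma}

\begin{proof}
(a) Let $\Theta$ increase from $0$ to $1$, with $\Theta'$ compactly supported in $J$. Only finitely many cells $B$ of $\bar u$ take values in the support of $\Theta'$. The function $\Theta(\bar u)-\sum_B\Theta(u_B)$ is locally constant, hence constant. So some $\Theta(u_B)$ increases by $1$ between $y\ll0$ and $y\gg0$.

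(b) Suppose that the point $x$ lies in no pocket. Since $\bar u$ is locally constant for large $|y|$, we can join $x$ within $\{\bar u>\sup J\}$ to the right end of the strip through $\{t>t_0\}$, and to the left end through $\{t<t_0\}$. The resulting arc avoids $B$ and crosses the line $t=t_0$ only at $x$. It thus separates the points of $B_{t_0}$ above $x$ from those below $x$. This is impossible because $B$ is connected.
\end{proof}

\subsection{The excess length of a segment}

We measure how far the graph over a segment is from being straight by
\[
D(x,x'):=\int_0^1\big(\nabla v(x+s(x'-x))\cdot(x'-x)\big)^2ds-\big(v(x')-v(x)\big)^2 .
\]
Clearly $0\le D(x,x')\le C_v|x-x'|^{2+2\alpha}$. A \emph{triple of step $h$} consists of points $x_0,x_1,x_2$ at times $t_0-h$, $t_0$, $t_0+h$. For a triple we write
\[
\delta^2W:=W(x_0)-2W(x_1)+W(x_2),\qquad \Delta:=D(x_0,x_2)-2D(x_0,x_1)-2D(x_1,x_2).
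\]
Fix a reference level $p_c$ and a reference line $y=L(t)$. We subtract $p_cy$ from $v$ and apply a shear, so that $p_c=0$ and $L=0$. This does not affect $F$, $q$, $D$ or \eqref{chain}. Let $W_0=y$ and $W_1=v$. Define $W_2$, up to an affine function of $t$, by
\[
\partial_yW_2=\tfrac12u^2,\qquad \partial_t^2W_2(t,0)=(uv_{tt})(t,0).
\]

\begin{lemma}\label{ident}
(a) For a triple of step $h$ in $\{|y|\le b\}$,
\begin{equation}\label{three}
\Delta=(\delta^2W_1)^2-2\,\delta^2W_0\,\delta^2W_2+\langle F,\chi\rangle .
\end{equation}
Here $\chi$ is piecewise affine with boundedly many convex pieces, it is supported in $\{|t-t_0|\le h,\ |y|\le b\}$, and $|\chi|\le Chb$.

(b) Let $\bar u$ be a rising truncation, let $\Theta$ be a smooth step as in the last proof, and put $\zeta_k=\Theta(\bar u)u^k/k!$ for $k=0,1,2$. Then
\begin{equation}\label{Z}
Z_k(t):=W_k(t,y)-\int\Big(\zeta_k-\1_{\{y'>y\}}\frac{u^k}{k!}\Big)(t,y')\,dy'
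\end{equation}
does not depend on $y$, and
\begin{equation}\label{ZZ}
\delta_h^2Z_k(t_0)=\langle q,\phi_h\zeta_k'''\rangle+\big\langle F,\phi_h(\zeta_k''-\delta_{k2}\1_{\{y>0\}})\big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
(a) First let $v$ be smooth, and put $\mathcal A=-2\int_0^y(y-y')F(t,y')\,dy'$. The tensor $e=\nabla v\otimes\nabla v-\mathcal A\,dt^2$ satisfies Saint-Venant's condition
\[
\partial_y^2e_{tt}-2\partial_t\partial_ye_{ty}+\partial_t^2e_{yy}=0.
\]
Hence $e=\nabla w+\nabla w^T$ for some $w=(w_1,w_2)$. One computes $\partial_yw_2=u^2/2$ and $\partial_t^2w_2=uv_{tt}+\frac12\partial_y\mathcal A$, so we may take $W_2=w_2$. Integration along a segment gives
\[
D(x,x')=2(w(x')-w(x))\cdot(x'-x)-(v(x')-v(x))^2+(t'-t)\int_{[x,x']}\mathcal A\,dt .
\]
By the parallelogram law, and since $\delta^2t=0$, the first two terms produce the first two terms of \eqref{three}. The last one produces
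\[
2h\Big(\int_{[x_0,x_2]}-\int_{[x_0,x_1]}-\int_{[x_1,x_2]}\Big)\mathcal A\,dt,
\]
which has the form $\langle F,\chi\rangle$. For general $v$ we mollify and use Lemma \ref{prod}(b),(c).

(b) The $y$-derivative of \eqref{Z} is zero, so we may take $y=0$. Integrate \eqref{chain} for $\zeta_k$ over all heights, and for $u^k/k!$ over $\{y>0\}$, using the same cutoff high up. The sharp cutoff at $y=0$ is again justified by mollification. On subtracting, the terms from the upper cutoff cancel. The boundary term at $y=0$ equals $\partial_t^2W_k(t,0)$. This gives \eqref{ZZ}.
\end{proof}

\section{A region of almost constant defect}\label{s3}

From now on we suppose that Theorem \ref{planar} is false. There are then counterexamples with $\theta:=100\epsilon$ arbitrarily small.

We call a function $\psi$ \emph{$\Lambda$-tame} for a rectangle with half-sides $(\ell,a)$ if $|\psi|\le\Lambda$ and
\[
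\osc_\gamma\psi\le\Lambda\big(\ell^{-1}\osc_\gamma t+a^{-1}\osc_\gamma u\big)\quad\text{for every connected set }\gamma .
\]
The functions paired with $q$ in \eqref{two}, \eqref{one} and \eqref{ZZ} are tame in all our applications. This follows from $\osc_\gamma\bar u\le\osc_\gamma u$, and from the fact that a connected set can leave a pocket or a cell only through a point where the factor in $t$ or the factor in $u$ vanishes. Let $R_1=[-1,1]\times(-1,1)$.

\begin{proposition}\label{blow}
After affine changes of variables, there are counterexamples $v_n$, a number $\kappa>0$, and cells $B_n\subset B_n^+$ over $2R_1$ and $8R_1$, such that $|B_n^+|=1$, $|B_n\cap\pi^{-1}(R_1)|\ge c>0$, and the following hold with some $\eta_n\to0$.
\begin{itemize}
\item[(P1)] If $\psi$ is $\Lambda$-tame for $R_1$ and supported in $B_n^+\cap\pi^{-1}(7R_1)$, then
\[
\Big|\langle q,\psi\rangle-\kappa\int\psi\Big|\le\eta_n\Lambda .
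\]
\end{itemize}
Let $R$ have half-sides $a\le1$ and $\ell=a^{8/5}$, with $8R\subset8R_1$. Let $B^+\subset B_n^+$ be a cell over $8R$ which meets $\pi^{-1}(2R)$.
\begin{itemize}
\item[(P2)] If $\psi$ is $\Lambda$-tame for $R$ and supported in $B^+\cap\pi^{-1}(7R)$, then $|\langle q,\psi\rangle|\le C\Lambda a^3\ell^{-2}|B^+|$.
\item[(P3)] Let $\psi$ be the sum of a $\Lambda$-tame function for $R$ and a piecewise affine function bounded by $\Lambda$, with boundedly many convex pieces. If $\psi$ vanishes outside a set of area at most $S$, where $S\ge|B^+|$, then $|\langle F,\psi\rangle|\le\eta_n\Lambda a^2\ell^{-2}S$.
\end{itemize}
The constants do not depend on $n$.
\end{proposition}

\begin{proof}
Fix a counterexample with $\theta$ small.

\emph{Step 1: atoms.} Consider rectangles $R$ whose half-sides $\ell,a$ are negative powers of $2$ and whose centres lie in $\ell\mathbb Z\times a\mathbb Z$. Let
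\[
\beta_R(t,p)=(1-|t-t_c|/\ell)_+(1-|p-p_c|/a)_+ .
\]
An \emph{atom} is a function $\psi=(\beta_R\circ\pi)\1_B\not\equiv0$, where $B$ is a cell over $2R$. The atoms with given half-sides form a partition of unity, and their cells overlap boundedly. Put
\[
\rho=\min(\ell,a),\qquad d=\frac{|\langle q,\psi\rangle|}{\int\psi+\theta|B|}.
\]
The cell $B$ contains a disc of radius $c_v\rho^2$, so $|B|\ge c_v\rho^4$. Lemma \ref{prod}(d) with $r=\rho^{15}$ therefore gives $d\le C_v\theta^{-1}\rho^{-15\epsilon}$.

Take dyadic half-sides $\ell'\le\sigma\ell$ and $a'\le\sigma a$, where $\sigma\le1$. Bilinear interpolation gives $\psi=\sum c_i\psi_i$. Here the $\psi_i$ are atoms with these half-sides and with cells $B_i\subset B$, and $c_i>0$ is the value of $\beta_R$ at the centre of the rectangle $R_i$. On $B_i$ we have $c_i\le\psi+C\sigma$, and hence
\begin{equation}\label{ref}
\sum c_i|B_i|\le C\int\psi+C\sigma|B| .
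\end{equation}
Fix a dyadic $\sigma_0$ with $C\sigma_0\le\frac14$. If $\sigma\le\sigma_0$, then \eqref{ref} shows that
\begin{equation}\label{child}
d_i\ge d/(1+C\theta)\quad\text{for some }i .
\end{equation}

\emph{Step 2: a root.} Take $\chi\in C_c^\infty(U)$ with $\langle q,\chi\rangle\neq0$. Let $\chi_h=\sum\chi(x_i)\psi_i$, where the sum runs over the atoms with $\ell=a=h$, and $x_i\in B_i$. By \eqref{diam} we have $\|\chi-\chi_h\|_\infty\le C_vh^{1/6}$, while $\|\chi-\chi_h\|_{C^{1/2}}\le C_v/h$. Lemma \ref{prod}(d) with $r=h^4$ gives $\langle q,\chi_h\rangle\to\langle q,\chi\rangle$. So some small atom has $d>0$.

By \eqref{child} there are then atoms with $\ell=a=h$ arbitrarily small and with $d\ge c_v$. We fix one and call it the root. Its size $h$ is chosen at the end.

\emph{Step 3: an almost extremal atom.} We only consider atoms with half-sides at most $h$ whose cells lie in the cell of the root. Define
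\[
\varrho=\min\big(\ell,(a^3/d)^{1/2}\big),\qquad \Psi=d\,|B|^{-\theta}\varrho^{5\theta}.
\]
The quantity $\Psi$ is increasing in $d$, and
\begin{equation}\label{Psi}
\Psi\le C_v\max(d,d^{1-5\theta/2})\rho^{\theta}.
\end{equation}
By Step 1, $\Psi^*:=\sup\Psi$ is finite. Take an atom with $\Psi\ge(1-\theta)\Psi^*$. Let $\ell_0$ be the largest dyadic number below $\sigma_0^2\varrho$, and $a_0$ the largest one below $(d\ell_0^2)^{1/3}$. By \eqref{child} there is an atom $\psi_0$ with these half-sides and with $d_0\ge d/(1+C\theta)$. It satisfies $\Psi_0\ge(1-C\theta)\Psi^*$. Since $\Psi_0\le\Psi^*$, we also have $d_0\le2d$. Consequently
\begin{equation}\label{nat}
C^{-1}\le d_0\ell_0^2a_0^{-3}\le C .
\end{equation}
The root shows that $\Psi^*\ge c_vh^{8\theta}$, so \eqref{Psi} gives $d_0\ge c_v\rho_0^{9\theta}$. With \eqref{nat} this implies, for small $h$,
\begin{equation}\label{small}
\ell_0\le a_0,\qquad \ell_0^{2-15\epsilon}a_0^{-2}\le C_vh^{1/2}.
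\end{equation}
Replacing $v$ by $-v$ changes the sign of $q$, so we may assume that $\langle q,\psi_0\rangle>0$.

Consider any finer atom with cell $B\subset B_0$, and let $\sigma=\min(\ell/\ell_0,a/a_0)$. Then $\varrho\ge\sigma^{3/2}\varrho_0\min(1,(d_0/d)^{1/2})$. The inequality $\Psi\le(1+C\theta)\Psi_0$ thus yields
\begin{equation}\label{upper}
d\le(1+C\theta)\,\sigma^{-9\theta}\big(|B|/|B_0|\big)^\theta d_0 .
\end{equation}

\emph{Step 4: consequences of extremality.} Write $\psi_0=\sum c_i\psi_i$, with both half-sides reduced by $2^{-s}$. For $2^{-s}=\sigma_0$, estimates \eqref{ref} and \eqref{upper} give
\[
\int\psi_0+\theta|B_0|\le(1+C\theta)\Big(\int\psi_0+\frac\theta4|B_0|\Big).
\]
Hence $\int\psi_0\ge c_*|B_0|$ with a universal $c_*>0$. For general $s$ we put
\[
e_i=(1+C_s\theta)\Big(\int\psi_i+\theta|B_i|\Big)-\frac{\langle q,\psi_i\rangle}{d_0}.
\]
With a suitable $C_s$, the same two estimates give
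\begin{equation}\label{def}
e_i\ge\Big(1-\big(|B_i|/|B_0|\big)^\theta\Big)\int\psi_i\ge0,\qquad \sum c_ie_i\le C'_s\theta|B_0| .
\end{equation}
In particular,
\begin{equation}\label{coh}
\sum c_i\Big|\frac{\langle q,\psi_i\rangle}{d_0}-\int\psi_i\Big|\le C''_s\theta|B_0| .
\end{equation}

Fix $s$ so large that $c_i\ge c_*/4$ implies $\beta_{R_0}\ge c_*/8$ on $8R_i$. Consider the sum $\sum c_i\int\psi_i\ge c_*|B_0|$. The terms with $c_i<c_*/4$ contribute at most $c_*|B_0|/4$. Those with $\int\psi_i<\delta|B_i|$ contribute at most $C\delta|B_0|$. By \eqref{def}, those with $|B_i|<\delta|B_0|$ contribute at most $2C'_s|B_0|/\log(1/\delta)$ once $\theta$ is small. For a small universal $\delta$ there is therefore an index with
\[
c_i\ge c_*/4,\qquad \int\psi_i\ge\delta^2|B_0| .
\]
Let $(\ell_1,a_1)$ be the half-sides of this $R_i$, and let $B_i^+\subset B_0$ be the cell over $8R_i$ which contains $B_i$.

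\emph{Step 5: tame functions.} Let $\psi$ be $\Lambda$-tame for a rectangle $R$ with $8R\subset8R_i$. Suppose that it is supported over $7R$, in a cell $B^+\subset B_0$ over $8R$. Put $\psi^{(k)}=\sum_j\psi(x_j)\psi_j$ with $x_j\in B_j$, using atoms whose half-sides are about $2^{-k}/100$ times those of $R$.

By the refinement formula, $\psi^{(k+1)}-\psi^{(k)}$ is a combination of atoms of generation $k+1$ with cells in $B^+$ and coefficients $O(2^{-k}\Lambda)$. The functions $\psi^{(k)}$ are $C\Lambda$-tame and converge uniformly to $\psi$, so they converge in $C^{1/2}$. By \eqref{upper},
\begin{equation}\label{tame}
|\langle q,\psi\rangle|\le C\Lambda d_0\sigma^{-9\theta}|B^+|,\qquad |\langle q,\psi-\psi^{(k)}\rangle|\le C2^{-k/2}\Lambda d_0\sigma^{-9\theta}|B^+| ,
\end{equation}
where $\sigma$ is the smaller of the two ratios between the half-sides of $R$ and of $R_0$.

\emph{Step 6: rescaling.} We use the variables $(t-t_c)/\ell_1$ and $y/b_1$ and the function $(v-p_cy)/(a_1b_1)$. Here $b_1$ is chosen so that $B_i^+$ gets area $1$. Then $R_i$ becomes $R_1$, $q$ is multiplied by $\ell_1^2a_1^{-3}$, and $F$ is multiplied by $\ell_1^2a_1^{-2}$. We do this along a sequence $\theta_n\to0$. By \eqref{nat} we may assume that $d_0\ell_1^2a_1^{-3}\to\kappa\in(0,\infty)$.

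To get (P1), apply \eqref{coh} to $\psi^{(k)}$, use \eqref{tame}, and let first $n$ and then $k$ tend to infinity. Property (P2) follows from \eqref{tame}, since $\ell^{-9\theta}\le a^3\ell^{-2}$.

For (P3) we work in the original variables, where the shorter half-side of $R$ is $\rho=\ell_1\ell$. There $[\psi]\le C_v\Lambda/\rho$ and $S\ge c_v\rho^4$. Lemma \ref{prod}(d) with $r=\rho^{15}$ gives $|\langle F,\psi\rangle|\le C_v\rho^{-15\epsilon}\Lambda S$. By \eqref{small} this implies (P3), provided that the root is chosen small enough for each $n$.
\end{proof}

\section{Estimates for cells}\label{s4}

In this section $R=I\times J$ and $B^+$ are as in (P2). Moreover, $B\subset B^+$ is a cell over $2R$, and $b$ is any number with $b\ge|B^+|/\ell$. The reference level is the centre of $J$, which we take to be $0$. Unless stated otherwise, constants do not depend on $n$ or on the cell.

\begin{lemma}\label{hull}
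For all $t_0$ in the interior of $2I$, the hull of $B$ satisfies
\[
\int_{H_{t_0}}(a^2+u^2)\,dy\le Ca^2b .
\]
Moreover, the pockets of Lemma \ref{top}(b) at time $t_0$ have total area at most $C\ell b$.
\end{lemma}

\begin{proof}
Let $\bar u=u_{B^+}$. We use functions $\Phi(p/a)$ with fixed profiles $\Phi\ge0$, whose third derivatives are supported in $(-4,4)$. By (P2) and (P3), the right-hand sides of \eqref{one} and of \eqref{two} with $h\le\ell$ are then at most $Cb$ in modulus, as long as $\zeta''$ lives on a set of area at most $C\ell b$.

First let $\Phi$ be a bump which equals $1$ on $[-3,3]$. Then $\int\mu\,dt\le C\ell b$. Averaging \eqref{two} over $h\in(0,\ell)$ gives $\mu(t_0)\le Cb$. This controls the part of $H_{t_0}$ where $|\bar u|\le3a$.

Next let $P$ be the union of the right pockets above the level $2a$. Let $\Phi$ be a step from $0$ to $1$ with $\Phi'$ supported in $(2,3)$. Apply \eqref{one} on $P$, starting from any time $t\ge t_0$. We find that $P_t\cap\{\bar u\ge3a\}$ has length at most $Cb$. Hence $|P|\le C\ell b$. We may therefore repeat the argument with $p^2\Phi(p)$ in place of $\Phi$, which gives
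\[
\int_{P_{t_0}\cap\{\bar u\ge3a\}}u^2\,dy\le Ca^2b.
\]
Left pockets, and pockets below the level $-2a$, are treated alike. Lemma \ref{top}(b) finishes the proof.
\end{proof}

\begin{lemma}\label{straight}
If $B$ is rising, then it lies within vertical distance $Cb$ of a line, and $|\Delta|\le Ca^2b^2$ for all triples in $B$.
\end{lemma}

\begin{proof}
Use Lemma \ref{ident}(b) with $\bar u=u_B$ and a step $\Theta$ of width $a$. For $(t,y)\in B$, the integrand in \eqref{Z} vanishes outside $H_t$ and is bounded by $|u|^k$. By Lemma \ref{hull} and continuity, $|W_k-Z_k|\le Ca^kb$ on $B$.

For $k=0$, formula \eqref{ZZ} does not involve the reference line, and (P2) and (P3) give $|\delta_h^2Z_0|\le Cb$. Thus $Z_0$ stays within $Cb$ of its chord. We take this chord as the reference line, which proves the first claim.

Now all functions paired with $F$ in \eqref{ZZ} and \eqref{three} live on sets of area at most $C\ell b$. We obtain $|\delta^2_hZ_k|\le Ca^kb$ and $|\langle F,\chi\rangle|\le Ca^2b^2$. The second claim follows from \eqref{three}.
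\end{proof}

The next lemma compares long segments with short ones. It uses only that $D\ge0$.

\begin{lemma}\label{join}
Let $t_j=t_0+jh$ and $T=2^sh$. For $-1\le j\le2^s+1$ let $E_j$ be a set of points at time $t_j$. Suppose that $|\Delta|\le\omega(2^ih)$ for all triples of step $2^ih$ taken from these sets. Suppose also that for each $0\le j<2^s$ there are points $z_i\in E_i$, $j-1\le i\le j+2$, which may depend on $j$, with $D(z_i,z_{i+1})\le D'$ for consecutive points. Then for all $x\in E_0$ and $x'\in E_{2^s}$,
\[
\frac{D(x,x')}{T^2}\le\frac{3D'}{h^2}+3\sum_{i=0}^{s}\frac{\omega(2^ih)}{(2^ih)^2}.
\]
\end{lemma}

\begin{proof}
Choose $x_j\in E_j$, beginning with $x$ and ending with $x'$. Write $\omega=\omega(h)$. Then
\begin{align*}
2D(x_j,z_{j+1})&\le D(z_{j-1},z_{j+1})+\omega\le4D'+2\omega,\\
2D(x_j,x_{j+1})&\le D(x_j,z_{j+2})+\omega\le2D(x_j,z_{j+1})+2D'+2\omega\le6D'+4\omega .
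\end{align*}
Now apply the definition of $\Delta$ along the dyadic subdivisions of $[t_0,t_0+T]$.
\end{proof}

\begin{proposition}\label{taut}
Let $B$ be rising. Let $\mathfrak D(B)$ be the supremum of $D(x,x')$ over $x,x'\in B$ whose times lie in $I$ and differ by $\ell/2$. Then $\mathfrak D(B)\le Ca^2b^2$.
\end{proposition}

\begin{proof}
Let $K$ be a large power of $2$, and put $a'=K^{-5}a$ and $\ell'=K^{-8}\ell$. Let $I'$ have half-length $\ell'$ and centre in $I$. There are $K^5/4$ intervals $J'$ of half-length $a'$ for which the intervals $8J'\subset2J$ are disjoint. By Lemma \ref{top}(a), $B$ contains a rising cell $B'$ over each $2I'\times2J'$. The corresponding cells $B'^+$ over $8I'\times8J'$ are disjoint subsets of $B$. By Lemma \ref{hull} their total area is at most $C\ell'b$. So one of them satisfies
\[
|B'^+|\le\ell'b',\qquad b':=C_1K^{-5}b,
\]
where $C_1\ge1$ does not depend on $K$. We call this $B'$ a successor of $B$.

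Apply Lemma \ref{join} with $T=\ell/2$ and $h=\ell'/2$, taking each group of four points $z_i$ from one successor. By Lemma \ref{straight}, there is a successor with
\[
\frac{\mathfrak D(B)}{\ell^2}\le3\,\frac{\mathfrak D(B')}{\ell'^2}+C_K\Big(\frac{ab}{\ell}\Big)^2 .
\]
We iterate this and obtain cells $B^{(k)}$ with parameters $\ell_k,a_k,b_k$. Since $a'b'/\ell'=C_1K^{-2}ab/\ell$, the resulting series converges for large $K$, and
\[
\frac{\mathfrak D(B)}{\ell^2}\le C\Big(\frac{ab}{\ell}\Big)^2+\liminf_{k\to\infty}\,3^k\,\frac{\mathfrak D(B^{(k)})}{\ell_k^2}.
\]

It remains to show that the last term is zero. Here $n$ and $B$ are fixed, and constants marked with a prime may depend on them. By Lemma \ref{straight}, the vertical extent $V_k$ of $B^{(k)}$ satisfies $V_{k+1}\le Cb_k+CK^{-8}V_k$. Hence $\operatorname{diam}B^{(k)}\le C'(C_1K^{-5})^k$. Since $v_n\in C^{1,\alpha}$, we get
\[
3^k\,\mathfrak D(B^{(k)})\,\ell_k^{-2}\le C'\big(3C_1^4K^{16-10(1+\alpha)}\big)^k .
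\]
As $\alpha\ge\frac{13}{20}$, this tends to zero if $K$ is a sufficiently large fixed number.
\end{proof}

\section{Proof that the defect term vanishes}\label{s5}

We pass to subsequences without relabelling them. Let $A_n\subset B_n^+$ be unions of cells over a fixed rectangle $R\subset7R_1$. Their \emph{density} $m$ is the weak limit, in the interior of $R$, of the images under $\pi$ of Lebesgue measure on $A_n$.

\subsection{Cells do not split}

\begin{lemma}\label{pde}
Every density $m$ is smooth. If $m$ vanishes on $I\times J'$ for a nonempty open interval $J'\subset J$, then $m=0$.
\end{lemma}

\begin{proof}
Apply \eqref{chain} to $\Phi(u)\1_{A_n}$ with $\Phi\in C_c^\infty(J)$, and test with a function of $t$. By (P1) and (P3), the limit satisfies
\[
\partial_t^2m=\kappa\,\partial_p^3m .
\]
The operator $\partial_t^2-\kappa\partial_p^3$ is semi-elliptic and hence hypoelliptic \cite[Theorem 11.1.11]{hormander}. For the second claim we use Holmgren's theorem in the following form \cite[Theorem 8.6.8]{hormander}. Let $O_1\subset O_2$ be open convex sets such that every characteristic line which meets $O_2$ also meets $O_1$. Then a solution in $O_2$ of a constant coefficient equation which vanishes in $O_1$ vanishes in $O_2$. In our case the characteristic lines are the lines $t=\text{const}$.
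\end{proof}

Applying the lemma to $B_n^+\cap\pi^{-1}(7R_1)$, we see that no area concentrates over the boundaries of smaller rectangles. Let $\bar u=u_{B_n^+}$. The next lemma uses the sign of $\kappa$.

\begin{lemma}\label{sign}
The part of the hull of $B_n$ on which $\bar u\ge3$ has area $o(1)$.
\end{lemma}

\begin{proof}
Let $\Phi=0$ on $(-\infty,2]$, with $0\le\Phi'''\not\equiv0$ supported in $(2,3)$. The polynomial $P_+(p)=\frac12\int\Phi'''(s)(p-s)^2ds$ has a positive lower bound on $\R$. Thus $\Phi\langle\bar u\rangle$ is nonnegative, and it is at least $c>0$ where $\bar u\ge3$.

Apply \eqref{one} on the union of the right pockets at time $t_0$. Their area is bounded by Lemma \ref{hull}. By (P1) and (P3),
\[
\mu(t_0)=-\kappa\int(t-t_0)_+\zeta'''+o(1)\le o(1),
\]
uniformly in $t_0$. The same holds for left pockets. Now use Lemma \ref{top}(b).
\end{proof}

\begin{lemma}\label{nothree}
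There are no three disjoint unions of cells in $B_n$, over one rectangle $R\subset2R_1$, whose densities are positive at a common point.
\end{lemma}

\begin{proof}
Suppose that $(t_*,p_*)$ is such a point. Choose a small open interval $J'\ni p_*$, and an open interval $J''$ whose closure lies in $J'\cap(-\infty,p_*)$. Let $0\le\Phi\in C_c^\infty(J'')$ be nonzero and let $I'=[t_*-h,t_*+h]$.

Consider those cells in $B_n$ over $I'\times J''$ which miss one end of the strip $I'\times\R$. By \eqref{one}, (P1) and (P3), the integral of $\Phi(u)$ over each slice of their union is at most $Ch+o(1)$. Their total contribution to $\iint\Phi(u)$ is thus at most $Ch^2+o(1)$. Each of the three given unions contributes at least $ch$. We fix $h$ so small that, in each of the three, the cells which meet both ends have total area bounded below.

Take all cells over $I'\times J'$ which contain such a crossing cell. There are finitely many, and each contains an arc which crosses the strip and on which $u<p_*$. They are therefore ordered by height. Let $T_n$ be the union of all of them except the highest and the lowest. One of the three unions contains neither extreme cell, so the density of $T_n$ is not zero.

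The components of $\{\bar u>p_*\}\cap(I'\times\R)$ which meet $T_n$ are trapped between the arcs of the two extreme cells. Hence they lie in the hull of $B_n$. Their parts with $\bar u<4$ form a union of cells over $I'\times(p_*,4)$. By Lemma \ref{sign} its density vanishes for $p>3$, and by Lemma \ref{pde} it vanishes identically. So the density of $T_n$ vanishes for $p>p_*$. By Lemma \ref{pde} again it is zero, which is a contradiction.
\end{proof}

\begin{proposition}\label{nosplit}
There are a rectangle $R_2$ and cells $A_n\subset B_n$ over $R_2$, whose density $m$ is smooth and positive on $\bar R_2$, with the following property. For each rectangle $R\subset R_2$, one cell $A_n(R)\subset A_n$ over $R$ contains all of $A_n\cap\pi^{-1}(R)$ except for area $o(1)$.
\end{proposition}

\begin{proof}
Consider families of disjoint unions of cells in $B_n$, over any one rectangle and along any subsequence, whose densities are positive at a common point. The cells $B_n$ form such a family with one member. By Lemma \ref{nothree} there is a family with the largest number of members. Restrict it to a small rectangle $R_2$ on whose closure all the densities are positive, and let $A_n$ be one member.

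Suppose that, along a subsequence, the largest cell of $A_n$ over some $R\subset R_2$ does not carry all the area. Then the cells over $R$ can be divided into two unions with nonzero densities. These densities are continuous and their sum is positive. Since $R$ is connected, they are positive at a common point. This gives a larger family, which is impossible. Finally we replace $A_n$ by $A_n(R_2)$.
\end{proof}

If $R\subset R'$, then $A_n(R)\subset A_n(R')$ for large $n$. Moreover, for rectangles with half-sides $(a^{8/5},a)$ and large $n$, the results of section \ref{s4} apply to cells in $A_n$ with $b=Ca$.

\subsection{The contradiction}

\begin{proof}[Proof of Theorem \ref{planar}]
We centre $R_2$ at the origin. Let $\lambda>0$ be small, let $a\ll\lambda$, and put $\ell=a^{8/5}$ and $I=[-3\lambda,3\lambda]$. We choose $a$ so that $\lambda/\ell$ is a power of $2$. Constants may now depend on $m$, but not on $\lambda$, $a$ or $n$. The symbol $o(1)$ refers to $n\to\infty$ with $\lambda$ and $a$ fixed.

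\emph{Step 1: a thin tube.} Cover a neighbourhood of $I$ by a chain of overlapping intervals $I_j$ of length $\ell$. Consecutive cells $A_n(I_j\times(3a,4a))$ intersect. Their union therefore contains a simple arc $\Gamma_+$ which crosses $I\times\R$. The levels $(-4a,-3a)$ give an arc $\Gamma_-$ in the same way. The substitution $v(t,y)\mapsto-v(t,-y)$ preserves all our assumptions, so we may suppose that $\Gamma_+$ lies above $\Gamma_-$.

Let $\mathcal T$ be the closed region between the arcs. At each time, the slices of both arcs lie in one cell $A_n(2R)$, where $R$ has half-sides $((2a)^{8/5},2a)$. The slice $\mathcal T_t$ lies in the hull of this cell. By Lemma \ref{hull}, the convex hull $E_t$ of $\mathcal T_t$ satisfies
\begin{equation}\label{tube}
\int_{E_t}(a^2+u^2)\,dy\le Ca^3 .
\end{equation}

Define $\hat u$ on $\mathcal T$ by cutting off $u_{A_n}$ at $\pm2a$. Extend it by $2a$ above $\mathcal T$ and by $-2a$ below $\mathcal T$. This is a rising truncation over $I\times(-2a,2a)$.

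The cell $A_n(I\times(-4a,2a))$ contains both $\Gamma_-$ and $A_n(I\times(-2a,2a))$, and it misses $\Gamma_+$. So $A_n(I\times(-2a,2a))$ lies below $\Gamma_+$. By symmetry it lies above $\Gamma_-$. The density of $\{|\hat u|<2a\}$ is therefore $m$.

\emph{Step 2: second differences.} Apply Lemma \ref{ident}(b) to $\hat u$, with a step $\Theta$ of width $a$, and put $\Phi_k=\Theta(p)p^k/k!$. By \eqref{tube}, $|W_k-Z_k|\le Ca^{k+1}$ on the sets $E_t$. By \eqref{ZZ}, (P1) and (P3),
\[
\delta_h^2Z_k=\kappa\iint\phi_h(t)\Phi_k'''(p)\,m(t,p)\,dp\,dt+o(1).
\]
As in Lemma \ref{straight}, we use the case $k=0$ first, to choose a reference line at bounded distance from $\mathcal T$. All terms involving $F$ are then $o(1)$. We have
\[
\int\Phi_0'''m\,dp=\int\Theta'\,\partial_p^2m\,dp,\qquad \int\Phi_1'''m\,dp=-\int\Phi_1''\,\partial_pm\,dp,
\]
and both are bounded. Also $\int\Phi_2'''m\,dp=m(t,0)+O(a)$. It follows that
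\begin{equation}\label{sec}
|\delta_h^2Z_k|\le Ch^2+o(1),\qquad \delta_h^2Z_2\ge ch^2-o(1).
\end{equation}
By \eqref{three}, every triple of step $h$ taken from the sets $E_t$ satisfies
\[
|\Delta|\le C(h^4+ah^2+a^4)+o(1).
\]

\emph{Step 3: an upper bound.} By Lemma \ref{top}(a), $\mathcal T\cap A_n$ contains a rising cell over $I'\times(-2a,2a)$ for every interval $I'\subset I$ of length $4\ell$. By Proposition \ref{taut}, this cell has $\mathfrak D\le Ca^4$. Let $|t_0|\le\lambda$, and take $x_0\in E_{t_0-\lambda}$ and $x_2\in E_{t_0+\lambda}$. Lemma \ref{join} with $h=\ell/2$ gives
\[
\lambda^{-2}D(x_0,x_2)\le C\big(\lambda^2+a\log(1/a)+a^{4/5}\big)+o(1).
\]
If $a$ is small enough in terms of $\lambda$, and $n$ is large, we conclude that
\begin{equation}\label{up}
D(x_0,x_2)\le C\lambda^4 .
\end{equation}

\emph{Step 4: a lower bound.} Let $R'=I'\times(-\lambda,\lambda)$ be centred at the origin, with half-sides $(\lambda^{8/5},\lambda)$. The cell $A_n(I'\times(2a,\lambda))$ meets $\Gamma_+$ and misses $\Gamma_-$, so it lies above $\Gamma_-$. Its area is at least $c\lambda|I'|$. Hence, at some time $t_0\in I'$, it contains a point $x_1$ which is at least $c\lambda$ higher than the lowest point of $E_{t_0}$.

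Both $x_1$ and $E_{t_0}$ lie in the hull of $A_n(2R')$. Lemma \ref{hull} thus gives
\[
c\lambda-Ca\le W_0(x_1)-Z_0(t_0)\le C\lambda,\qquad |W_2(x_1)-Z_2(t_0)|\le C\lambda^3 .
\]
Take $x_0$ and $x_2$ as in Step 3. If $\lambda$ is small, then \eqref{sec} shows that the triple $x_0,x_1,x_2$ has $\delta^2W_0\le-c\lambda$ and $\delta^2W_2\ge c\lambda^2$. By \eqref{three} and $D\ge0$,
\[
D(x_0,x_2)\ge\Delta\ge c\lambda^3-o(1).
\]
For small $\lambda$ this contradicts \eqref{up}.
\end{proof}

\section{Proof of rigidity}\label{s6}

We now prove Theorem \ref{main}, with the number $\alpha_0$ of Theorem \ref{planar}. We may assume that $\alpha<\frac23$. Near a given point, after a rotation, the image of $X$ is the graph of a function $v\in C^{1,\alpha}$ of three variables. We use these variables as $C^{1,\alpha}$ coordinates on $M$, and write
\[
f=\nabla v,\qquad S=(1+|f|^2)^{1/2},\qquad N=(-f,1)/S .
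\]
Let $\Omega_{jk}=S^2g(\partial_j,\mathrm{Rm}(\cdot,\cdot)\partial_k)$. With the summation convention and the Euclidean Hodge star, we define symmetric matrices $\mathsf M$ and $G$ by
\[
df_j\wedge df_k=\varepsilon_{jkm}\mathsf M_{mc}\,{*dx_c},\qquad \Omega_{jk}=\varepsilon_{jkm}G_{mc}\,{*dx_c}.
\]
Thus $\mathsf M$ is the distributional cofactor matrix of $\nabla^2v$, and $\partial_c\mathsf M_{mc}=0$. The matrix $G$ is of class $C^\alpha$, and it is invertible because $\mathcal G$ is. For $C^2$ graphs, equation \eqref{gauss} reads $\mathsf M=G$.

\subsection{Plane sections}

The first lemma rests on the fact that the tangential connection of $X$ is the Levi-Civita connection when $\alpha>\frac12$. This goes back to Borisov, see \cite{cds,di}.

\begin{lemma}\label{wg}
Fix $x_0$ and let $n_j=S(x_0)S^{-1}(f_j-f_j(x_0))$. Then
\begin{equation}\label{weak}
dn_j\wedge dn_k=\Omega_{jk}+O(r^{4\alpha-2})\quad\text{at }x_0,
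\end{equation}
locally uniformly in $x_0$. This holds both in space and on every plane through $x_0$. In particular, the restriction of $v$ to any plane satisfies (H1), with locally uniform bounds, and $\mathsf M\in C^{-\epsilon}_{\rm loc}$.
\end{lemma}

\begin{proof}
Mollify $X$ in smooth coordinates. By \cite[Proposition 1.6]{cds}, the metric induced by the mollification at scale $\rho$ differs from $g$ by $O(\rho^{2\alpha-1})$ in $C^1_{\rm loc}$. So the Christoffel symbols converge. For smooth vector fields $Y,Y'$ and a $C^1$ curve $\gamma$, we obtain in the limit
\begin{equation}\label{conn}
\int_\gamma dX(Y)\cdot d\big(dX(Y')\big)=\int_\gamma g(Y,\nabla Y'),
\end{equation}
with a Young integral on the left.

Choose a smooth orthonormal frame $e_i$ whose connection forms $\omega_{ij}=g(e_i,\nabla e_j)$ vanish at $x_0$. Put
\[
E_i=dX(e_i),\qquad a_{ik}=E_i\cdot E_k(x_0),\qquad b_i=E_i\cdot N(x_0),\qquad \nu_i=N\cdot E_i(x_0).
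\]
By \eqref{conn}, along curves we have $da_{ji}=\omega_{ij}-(E_i-E_i(x_0))\cdot dE_j$. Hence the $C^\alpha$ seminorm of $a_{ji}$ on $B_r(x_0)$ is $O(r^\alpha)$. The relation $E_i\cdot N=0$ reads
\[
\nu_i+b_i=(\delta_{ik}-a_{ik})\nu_k+\tfrac12|N-N(x_0)|^2b_i ,
\]
so the seminorm of $\nu_i+b_i$ is $O(r^{2\alpha})$. Finally, $E_i\cdot dE_j=a_{ik}\,da_{jk}+b_i\,db_j$. For every planar rectangle $Q\subset B_r(x_0)$ we therefore get
\[
\oint_{\partial Q}\nu_i\,d\nu_j=\oint_{\partial Q}\omega_{ij}+O(r^{4\alpha})=\int_Qg(e_i,\mathrm{Rm}(\cdot,\cdot)e_j)+O(r^{4\alpha}).
\]
The functions $n_j=-S(x_0)\,N\cdot\partial_jX(x_0)$ are constant linear combinations of the $\nu_i$. Since $2+\alpha>4\alpha$, it follows that $\oint_{\partial Q}n_j\,dn_k=\int_Q\Omega_{jk}+O(r^{4\alpha})$. A test function on a plane is a superposition of indicator functions of rectangles, weighted by its mixed second derivative. This gives \eqref{weak} on planes. Integration over parallel planes gives it in space.

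By Taylor's formula,
\begin{equation}\label{taylor}
dn_j\wedge dn_k=df_j\wedge df_k+f^*\varphi_1+f^*\varphi_2 .
\end{equation}
Here $\varphi_1$ and $\varphi_2$ are closed two-forms, the coefficients of $\varphi_1$ are linear in $p-f(x_0)$, and $\varphi_2$ vanishes to second order at $f(x_0)$. Lemma \ref{prod}(c) now shows that $df_j\wedge df_k=O(r^{-\epsilon})$.
\end{proof}

We shrink the chart. By hypothesis there are then $k_0>0$ and a nonempty open set $\mathcal O\subset S^2$ such that, for $\nu\in\mathcal O$, the plane $\nu^\perp$ has sectional curvature at least $2k_0$ at every point.

\begin{lemma}\label{noline}
If $\nu\in\mathcal O$ and $e\perp\nu$ is a unit vector, then $\osc\partial_ev\ge c\delta^3$ on every sufficiently short segment with direction $e$ and length $\delta$.
\end{lemma}

\begin{proof}
Let $\omega$ be this oscillation and let $x_\pm$ be the ends of the segment. Their distance $2s$ in $(M,g)$ is comparable to $\delta$. The graph over the segment has length at most $(1+C\omega^2)|X(x_+)-X(x_-)|$, so
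\[
\tfrac14|X(x_+)-X(x_-)|^2\ge s^2(1-C\omega^2).
\]
Let $\bar X$ be the midpoint of $X(x_+)$ and $X(x_-)$. As $X$ does not increase distances, the parallelogram law gives
\begin{equation}\label{par}
|X(z)-\bar X|^2\le\max_\pm\operatorname{dist}(z,x_\pm)^2-s^2+C\omega^2s^2\quad\text{for all }z .
\end{equation}

Let $z_0$ be the midpoint of the geodesic from $x_-$ to $x_+$. For small $\delta$ this geodesic is almost parallel to $e$. So there is a unit normal $\xi$ to it at $z_0$ which spans with it a plane of curvature $K\ge k_0$. Let $z_h=\exp_{z_0}(h\xi)$. By the first variation formula, the smooth function $\operatorname{dist}(z_h,x_\pm)^2-s^2-h^2$ of $(s,h)$ is divisible by $s^2h^2$. The usual expansion of the distance then reads
\[
\operatorname{dist}(z_h,x_\pm)^2=s^2+h^2-s^2h^2\big(\tfrac13K+O(s+h)\big).
\]
On the other hand, $|X(z_h)-X(z_0)|\ge h(1-Ch^{2\alpha})$, because the image of a geodesic has a $C^\alpha$ unit tangent. Take $h=s^2$ and apply \eqref{par} to $z_0$ and $z_h$. This gives
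\[
h(1-Cs^{4\alpha})\le h(1-k_0s^2/8)+C\omega s .
\]
Since $4\alpha>2$, we conclude that $\omega\ge cs^3$.
\end{proof}

\subsection{The Gauss equation and smoothness}

\begin{proposition}\label{cubic}
Let $v^\rho$ be the mollifications of $v$, and put $T^\rho_{l,mc}=\partial_lv^\rho\,(\cof\nabla^2v^\rho)_{mc}$. Then $T^\rho_{l,mc}\to f_l\mathsf M_{mc}$ in the sense of distributions.
\end{proposition}

\begin{proof}
Let $\nu\in\mathcal O$ and let $e\perp\nu$ be a unit vector. By Lemmas \ref{wg} and \ref{noline}, Theorem \ref{planar} applies locally on every plane normal to $\nu$, with $e$ as the vertical direction. On such a plane, $T^\rho(e;\nu,\nu)$ converges to $\mathcal J[p]=uF$. Integrating over the planes, we get
\[
T^\rho(e;\nu,\nu)\to(f\cdot e)\,\mathsf M(\nu,\nu).
\]
Moreover, since cofactor matrices are divergence free,
\[
T^\rho_{l,lc}=\partial_l\big(v^\rho(\cof\nabla^2v^\rho)_{lc}\big)\to\partial_l(v\mathsf M_{lc})=f_l\mathsf M_{lc}.
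\]

It suffices to show that these linear functionals separate the tensors $T$ which are symmetric in the last two indices. Suppose that they all vanish on $T$. The polynomial $T(\cdot\,;\nu,\nu)\times\nu$ then vanishes on an open cone, and hence everywhere. So $T(\cdot\,;\nu,\nu)=(\xi\cdot\nu)\nu$ for some vector $\xi$. Finally $0=T_{l,lc}=2\xi_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{cubic}, the term $f^*\varphi_1$ in \eqref{taylor} is a combination of the products $(f_l-f_l(x_0))\mathsf M_{mc}$. These are $O(r^{\alpha-\epsilon})=O(r^{4\alpha-2})$ at $x_0$. Thus \eqref{weak} gives $\mathsf M-G=O(r^{4\alpha-2})$ at every point, that is, $\mathsf M=G$.

Next we pass to the limit in the identity $\partial_cT^\rho_{l,mc}=\delta_{lm}\det\nabla^2v^\rho$. We find $\partial_c(f_lG_{mc})=\delta_{lm}\mathsf d$ for a scalar distribution $\mathsf d$. Since $\partial_cG_{mc}=0$ and $\alpha>\frac12$, Lemma \ref{prod}(b) gives
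\[
\nabla^2v=\mathsf d\,G^{-1},\qquad \mathsf d\in C^{\alpha-1}_{\rm loc}.
\]
Fix $x_0$ and let $P=G(x_0)^{-1}$. At $x_0$ we then have $v_{ij}=\mathsf dP_{ij}+O(r^{2\alpha-1})$. The symmetry of third derivatives implies
\[
P_{ij}\partial_k\mathsf d-P_{ik}\partial_j\mathsf d=O(r^{2\alpha-2}).
\]
Contracting with $G_{ij}(x_0)$ gives $2\partial_k\mathsf d=O(r^{2\alpha-2})$. This is locally uniform in $x_0$, so $\mathsf d\in C^{2\alpha-1}_{\rm loc}$ and $v\in C^2$.

It follows that $N$ is of class $C^1$ on $M$. The shape operator is continuous and satisfies \eqref{gauss}. Locally it is therefore one of the smooth tensors $\pm(\det\mathcal G)^{1/2}\mathcal G^{-1}$. For a smooth orthonormal frame, \eqref{conn} gives
\[
dE_j=\omega_{ij}E_i-(E_j\cdot dN)N,\qquad dN=-dX\circ A .
\]
This is a linear system for $(E_1,E_2,E_3,N)$ with smooth coefficients. Up to the sign of $N$, the coefficients depend only on $g$. Hence $X$ is smooth, and two immersions differ locally by a Euclidean isometry. This isometry is unique, because no open piece of the image lies in a hyperplane. Since $M$ is connected, it is the same everywhere.
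\end{proof}

\section{Conclusion}\label{s7}

We have shown that $\frac23$ is not the threshold for the rigidity of \eqref{iso}. Three structural facts were needed beyond the commutator estimate.
\begin{enumerate}
\item For a gradient map, the defect in the chain rule governs the area of each cell separately, through \eqref{chain}.
\item The excess length $D$ is nonnegative. Through \eqref{three}, this rules out a constant nonzero defect.
\item In three dimensions, the defects of plane sections and one trace identity determine the whole cubic defect. Once it vanishes, the Hessian satisfies an overdetermined linear system.
\end{enumerate}
Our argument gives no numerical value for $\alpha_0$, and it does not reach the conjectured exponent $\frac12$. The positive sectional curvature was used only in Lemma \ref{noline}.

\appendix
\section{Products of H\"older distributions}\label{app}

We write $C^\beta=B^\beta_{\infty,\infty}$, and all statements are local. For a distribution $T$ in $d$ variables, ``$T=O(r^\beta)$ at $x_0$'' means that $|\langle T,\chi\rangle|\le Cr^{\beta+d}$ for all small $r$ and all $\chi\in C_c^\infty(B_r(x_0))$ with $|\nabla^j\chi|\le r^{-j}$ up to a fixed order. We also set
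\[
[\psi]=\|\psi\|_{L^1}+\sup_{h\ne0}|h|^{-1/2}\|\psi(\cdot+h)-\psi\|_{L^1}.
\]

\begin{lemma}\label{prod}
Let $\frac12<\alpha<1$.
\begin{itemize}
\item[(a)] For $\beta<0$, we have $T\in C^\beta$ if and only if $T=O(r^\beta)$ locally uniformly. If the latter holds with $\beta>0$, then $T=0$.
\item[(b)] For $-\alpha<\beta<0$, multiplication is continuous from $C^\alpha\times C^\beta$ to $C^\beta$. It is associative, and it obeys the Leibniz rule and the chain rule for $C^\alpha$ functions. If $\|h\|_{L^\infty}+r^\alpha[h]_{C^\alpha}=O(r^\gamma)$ on $B_{2r}(x_0)$ and $T\in C^\beta$, then $hT=O(r^{\beta+\gamma})$ at $x_0$.
\item[(c)] Let $f\in C^\alpha$ and let $\varphi=d\omega$ be a smooth two-form on the target. Then $f^*\varphi:=d(f^*\omega)$ lies in $C^{2\alpha-2}$. If $\varphi$ vanishes to order $j$ at $f(x_0)$, then $f^*\varphi=O(r^{(j+2)\alpha-2})$ at $x_0$. If smooth maps are bounded in $C^\alpha$ and converge uniformly to $f$, their pullbacks converge in $C^{-s}$ for all $s>2-2\alpha$. In particular, they converge against compactly supported $BV$ functions.
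\item[(d)] If $T\in C^{-\epsilon}$ with $0<\epsilon\le\frac16$, and $0<r<1$, then
\[
|\langle T,\psi\rangle|\le C_T\big(r^{-\epsilon}\|\psi\|_{L^1}+r^{1/3}[\psi]\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) and the continuity in (b) are standard, see \cite[Chapter 2]{bcd}. On curves, the product is Young's integral \cite{young}. The algebraic rules follow by mollification, and the local estimate follows by scaling.

For (c), choose $\omega$ vanishing to order $j+1$ at $f(x_0)$, and apply (b) with $\beta=\alpha-1$. Convergence in distributions follows from (b), and interpolation gives the rest. See also \cite{bn}.

For (d), the Littlewood--Paley decomposition bounds the pairing by
\[
C_T\sum_{j\ge0}2^{j\epsilon}\min\big(\|\psi\|_{L^1},2^{-j/2}[\psi]\big).
\]
Split this sum at $2^{-j}=r$.
\end{proof}

\end{document}
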